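# Scattering from obstacles and passive materials: the optimal resolvent bound for most frequencies

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a scatterer in $\mathbb R^n$ that traps waves, the cut-off Helmholtz resolvent can be exponentially large in the wavenumber $k$. Lafontaine, Spence and Wunsch showed that it is $O(k^{5n/2+\epsilon})$ outside a set of wavenumbers of arbitrarily small measure. This paper determines the true rate. For a nondecreasing function $\omega$, the bound $O(k^{n-1}\omega(k))$ holds in this sense for all sound-soft obstacles if and only if $\int^\infty dk/(k\,\omega(k))<\infty$. The upper bound follows from passivity and requires no information on resonances. It extends to bounded measurable, anisotropic and dispersive materials and to Maxwell's equations, where it is again optimal. The lower bound is attained by a Lipschitz obstacle with connected exterior and by a smooth medium. As an application, boundary element and finite element methods are shown to be polynomially stable at most frequencies on every mesh.

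*Keywords:* resolvent estimates, trapping, passive material laws, Helmholtz equation, Maxwell's equations.

## 1 Introduction and setting

The accuracy of numerical methods for time-harmonic waves depends on the norm of the solution operator. For the Helmholtz equation outside a smooth nontrapping obstacle, the cut-off resolvent $\mathcal R(k)$ has norm $O(k^{-1})$ on $L^2$. For general smooth obstacles, Burq (1998) proved the bound $e^{Ck}$, and exponential growth does occur along sequences of wavenumbers; see, e.g., Betcke et al. (2011).

Lafontaine, Spence & Wunsch (2021) showed that such wavenumbers are rare. For all $k_0,\delta,\epsilon>0$ there is a set $J$ of Lebesgue measure $|J|\le\delta$ such that
$$\|\mathcal R(k)\|\le Ck^{5n/2+\epsilon}\qquad\text{for }k\in[k_0,\infty)\setminus J. \tag{1.1}$$
Their proof combines resonance counting with the semiclassical maximum principle, and gives somewhat smaller exponents under further assumptions on the resonances. The penetrable disc had been treated by Capdeboscq (2012).

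Estimate (1.1) is the usual justification for assuming a polynomially bounded solution operator in high-frequency error analysis; see, e.g., Galkowski, Rachh & Spence (2025). Chandler-Wilde & Sadeghi (2026) obtain bounds of the same kind for integral equations on general compact obstacles, with an exponent above $2n$. For Maxwell's equations, explicit bounds are known under conditions that exclude trapping; see Chaumont-Frelet, Moiola & Spence (2023) and the preprint arXiv:2612.07811.

These results leave open what the optimal rate in (1.1) is. We answer this question, for the Helmholtz and for the Maxwell equations.

### 1.1 The scattering problems

Let $n\ge2$, let $B_r\subset\mathbb R^n$ be the open ball of radius $r$ about the origin, and put $B=B_3$. The obstacle is a compact, possibly empty set $O\subset B_1$, and $\Omega=\mathbb R^n\setminus O$. All coefficients equal the identity outside $B_1$. By scaling, any bounded region of observation can be placed in $B$.

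We consider outgoing solutions of the Helmholtz equation
$$-\operatorname{div}(\alpha^{-1}\nabla u)-k^2\beta u=f\quad\text{in }\Omega \tag{1.2}$$
and, for $n=3$, of Maxwell's equations
$$-ik\varepsilon E-\operatorname{curl}H=f,\qquad -ik\mu H+\operatorname{curl}E=g\quad\text{in }\Omega. \tag{1.3}$$
For data supported in $B$, the cut-off resolvents are $\mathcal R(k):f\mapsto u|_B$ and $\mathcal R_{\rm Max}(k):(f,g)\mapsto(E,H)|_B$. Their norms are taken in $L^2$. Since (1.3) is of first order, $\mathcal R_{\rm Max}(k)$ is to be compared with $k\mathcal R(k)$.

### 1.2 Examples of obstacles and material laws

For (1.2), the obstacle may be an arbitrary compact sound-soft set or a sound-hard Lipschitz body. For (1.3), it is a perfectly conducting Lipschitz body.

The coefficients may be any bounded, measurable, uniformly positive definite functions of $x$. They may also depend on the Laplace variable $s$, which equals $-ik$ in (1.2)–(1.3). Typical dispersive contributions are the Debye, Drude–Lorentz and fractional terms
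$$\frac{b(x)}{s+\lambda},\qquad\frac{b(x)}{s^2+\gamma s+\lambda},\qquad\frac{b(x)}{s^\eta+\lambda}, \tag{1.4}$$
with bounded $b\ge0$, constants $\gamma,\lambda\ge0$ and $0<\eta<2$.

### 1.3 Outline and contributions

Our starting point is the argument of Nick, Burkhard & Lubich (2023) for time-dependent scattering from dispersive materials. There, passivity and Green's formula make the scattering operator of positive type for $\operatorname{Re}s>0$, and this property passes to finite-dimensional subspaces. The resulting bounds degenerate as $\operatorname{Re}s\to0$. We use the same positivity to reach the imaginary axis: an analytic matrix function of positive type cannot be large on a large part of the boundary of the half-plane.

Section 2 writes both scattering problems as one passive first-order system. Section 3 gives the required inequality for matrix functions, which is known in essence.

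In Section 4 we compress the resolvent to a matrix of dimension $O(k^n)$. This yields the first main result, Theorem 4.3, which implies
$$\big|\{k\in[K,2K]:k\|\mathcal R(k)\|>t\}\big|\le CK^n/t \tag{1.5}$$
and the same bound for $\|\mathcal R_{\rm Max}(k)\|$. In particular, $k^{5n/2+\epsilon}$ in (1.1) can be replaced by $k^{n-1}(\log k)^{1+\epsilon}$. Up to logarithms, the exponent drops from $5$ to $1$ in two dimensions and from $7.5$ to $2$ in three. For Maxwell's equations with general rough or dispersive coefficients, we know of no earlier polynomial bound. Proposition 4.5 treats the black-box setting of Lafontaine, Spence & Wunsch (2021).

Section 5 contains the second main result, Theorem 5.3, which reverses (1.5) for suitable scatterers. Corollary 5.4 then characterizes the admissible growth rates. The examples are a Lipschitz obstacle and a smooth anisotropic medium; we make no optimality claim within the class of smooth obstacles.

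Section 6 applies the upper bound to the single layer operator and to Galerkin discretizations.

## 2 Reformulation as a passive system

Inner products are anti-linear in the first argument, $\operatorname{Re}T=(T+T^*)/2$, and $\|\cdot\|_D$ is the $L^2(D)$ norm. Fields on $\Omega$ are extended by zero.

### 2.1 Passivity conditions

In the acoustic and the electromagnetic case, respectively, we set
$$U=(p,v),\quad M_0U=(\operatorname{div}v,\nabla p),\quad Q=\operatorname{diag}(\beta,\alpha),$$
$$U=(E,H),\quad M_0U=(-\operatorname{curl}H,\operatorname{curl}E),\quad Q=\operatorname{diag}(\varepsilon,\mu).$$
The operator $M_0=\sum_jA_j\partial_j$ is skew-adjoint on $L^2(\mathbb R^n)$. We write $A(\xi)=\sum_j\xi_jA_j$.

The material law $Q(s)$ is an analytic $L^\infty$-valued function for $\operatorname{Re}s>0$, equal to the identity outside $B_1$. We assume that there are $c_0,k_0>0$ such that
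$$\operatorname{Re}\,(sQ(s))\ge c_0\operatorname{Re}s\qquad\text{for }\operatorname{Re}s>0, \tag{2.1}$$
$$\operatorname{Re}Q(s)\ge c_0,\quad |Q(s)|\le c_0^{-1}\qquad\text{for }\operatorname{Re}s>0,\ |s|\ge k_0, \tag{2.2}$$
and that $Q$ extends continuously to $s=-ik$ for $k>k_0$.

Condition (2.1) is the strong passivity condition of Nick, Burkhard & Lubich (2023, Section 2.2). Each term $q(s)$ in (1.4) satisfies $\operatorname{Re}(sq(s))\ge0$ and tends to zero uniformly as $|s|\to\infty$. Adding finitely many of them to a positive definite coefficient therefore gives an admissible law.

### 2.2 Boundary conditions and eigenvalue counting

In the acoustic case, let $V$ be a closed subspace of $H_0^1(\Omega)$, or of $H^1(\Omega)$ if the obstacle is Lipschitz. We require that $V$ contain all $H^1$ functions that vanish near $\overline{B_1}$. The two full spaces give the sound-soft and sound-hard problems; other choices occur in Section 6. Let $\mathcal H=\overline V\times L^2(\Omega)^n$, with the closure taken in $L^2$, and let $\mathsf D=\nabla$ with domain $V$.

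In the electromagnetic case, let $\mathcal H=L^2(\Omega)^3\times L^2(\Omega)^3$ and $\mathsf D=\operatorname{curl}$ with domain $H_0(\operatorname{curl},\Omega)$.

In both cases $\mathsf D$ is closed and densely defined, so that
$$M=\begin{pmatrix}0&-\mathsf D^*\\ \mathsf D&0\end{pmatrix}$$
is skew-adjoint on $\mathcal H$. Let $\mathcal H_B$ consist of the fields in $\mathcal H$ that vanish outside $B$. Restricting $\mathsf D$ to functions that vanish outside $B$ defines, in the same way, a skew-adjoint operator $M_B$ on $\mathcal H_B$.

**Lemma 2.1.** *The operators $M$ and $M_B$ have the following properties.*

*(i) Let $\chi\in C_c^\infty(B)$ be real and equal to $1$ near $\overline{B_1}$. If $U\in D(M)$, then $\chi U\in D(M)\cap D(M_B)$ and $M(\chi U)=M_B(\chi U)=\chi MU+A(\nabla\chi)U$.*

*(ii) On fields vanishing near $\overline{B_1}$, the operators $M$ and $M_0$ have the same domain and agree.*

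*(iii) For $\Lambda\ge1$, the spectral subspace of $M_B$ for $0<|\lambda|\le\Lambda$ has dimension at most $C_W\Lambda^n$. If $V\subset H_0^1(\Omega)$, then $C_W$ depends only on $n$.*

*Proof.* Multiplication by $\chi$ and $1-\chi$ preserves the domain of $\mathsf D$. Thus (i) and (ii) follow from the product rule, applied to the test function in the case of $\mathsf D^*$.

In the acoustic case, the nonzero eigenvalues of $M_B$ are $\pm i\sqrt{\lambda_j}$, where $\lambda_j$ are the nonzero eigenvalues of the form $\|\nabla p\|^2$ on $\{p\in V:p=0\text{ outside }B\}$. If $V\subset H^1_0(\Omega)$, this is a subspace of $H_0^1(B)$, and (iii) follows from the min–max principle and Weyl's law for $B$. For $V\subset H^1(\Omega)$, one first applies an extension operator that is bounded in $H^1$.

In the electromagnetic case, (iii) follows from the theorem of Birman & Solomyak (1987): in a bounded Lipschitz domain with perfectly conducting boundary, the nonzero Maxwell spectrum is discrete, and its counting function is asymptotic to a constant times $\Lambda^3$. ∎

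### 2.3 Positivity of the resolvent

Let $Z(s)$ be multiplication by $sQ(s)$ followed by the orthogonal projection onto $\mathcal H$. It acts as $s$ outside $B_1$ and commutes with multiplication by functions that are constant on $B_1$.

**Lemma 2.2.** *The operator $R(s)=(Z(s)+M)^{-1}$ exists and is analytic for $\operatorname{Re}s>0$, with*
$$\operatorname{Re}R(s)\ge0,\qquad\|R(s)\|\le\frac1{c_0\operatorname{Re}s}.$$

*Proof.* Let $F=(Z(s)+M)U$. The skew-adjoint part drops out of $\operatorname{Re}(U,F)$, and (2.1) gives $\operatorname{Re}(U,F)\ge c_0\operatorname{Re}s\,\|U\|^2$. The same holds for the adjoint $Z(s)^*-M$. This proves invertibility and both inequalities. Analyticity follows from that of $Z$. ∎

The quantity that we estimate is
$$\rho(k)=\sup_{0<\sigma\le1}\|R_B(\sigma-ik)\|\in[0,\infty],\qquad R_B(s)=\mathbb 1_BR(s)\mathbb 1_B.$$
It is lower semicontinuous and hence measurable.

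To relate $\rho$ to (1.2), let $s=\sigma-ik$ with $0<\sigma\le1$ and $k\ge k_0+1$. Suppose that $p\in V$ satisfies
$$\mathsf a_s(q,p):=s^2(q,\beta p)+(\nabla q,\alpha^{-1}\nabla p)=(q,f)+(\nabla q,g)\qquad\forall q\in V, \tag{2.3}$$
with $f,g$ supported in $B$. With $v=s^{-1}(g-\alpha^{-1}\nabla p)$, the field $(Z(s)+M)(p,v)$ is the projection of $(f/s,\alpha g)$ onto $\mathcal H$. Hence
$$k\|p\|_B+\|\nabla p\|_B\le C(1+k\rho(k))\,(k^{-1}\|f\|+\|g\|), \tag{2.4}$$
$$k\|p\|_B\le\rho(k)\|f\|\qquad\text{if }g=0. \tag{2.5}$$

### 2.4 The free resolvent

Let $G(s)=(s^2-\Delta)^{-1}$ on $\mathbb R^n$. As a map from $L^2(B)$ to $H^j(B)$, $j=0,1,2$, it extends norm-continuously to $\operatorname{Re}s\ge0$, $|s|\ge1$, and has norm at most $C|s|^{j-1}$ there (Agmon, 1975, Section 4 and Appendix A).

Let $R_0(s)=(s+M_0)^{-1}$. In the acoustic case, $R_0(s)(f,g)=(p,s^{-1}(g-\nabla p))$ with $p=G(s)(sf-\operatorname{div}g)$. In the electromagnetic case, $R_0(s)=(s-M_0-s^{-1}\nabla\operatorname{div})G(s)$. Therefore $\mathbb 1_BR_0(s)\mathbb 1_B$ is norm-continuous in the same region, and
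$$\|\mathbb 1_BR_0(s)\mathbb 1_B\|\le C\qquad\text{for }\operatorname{Re}s\ge0,\ |s|\ge1. \tag{2.6}$$

## 3 A weak-type inequality for matrix functions of positive type

The scalar case of the next lemma is classical; see Loomis (1946). Operator versions are due to Naboko (1990) and were used for random Schrödinger operators by Aizenman et al. (2006). We include a short proof, because the linear dependence on the dimension determines our exponent.

**Lemma 3.1.** *Let $Y(s)\in\mathbb C^{N\times N}$ be analytic for $\operatorname{Re}s>0$, with $\operatorname{Re}Y(s)\ge0$ and $\|Y(s)\|\le\gamma/\operatorname{Re}s$. Then, for all $t>0$,*
$$\Big|\Big\{k\in\mathbb R:\sup_{\sigma>0}\|Y(\sigma-ik)\|>t\Big\}\Big|\le\frac{12\pi\gamma N}{t}.$$

*Proof.* The matrix $t+Y$ is invertible, with $\|(t+Y)^{-1}\|\le1/t$. Put $\Theta=Y(t+Y)^{-1}$. For $x=(t+Y)y$,
$$\operatorname{Re}(x,\Theta x)=t\operatorname{Re}(y,Yy)+|Yy|^2\ge|Yy|^2. \tag{3.1}$$
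Hence $\operatorname{Re}\Theta\ge0$, and $h=\operatorname{Re}\operatorname{tr}\Theta$ is a harmonic function with $0\le h(s)\le\gamma N/(t\operatorname{Re}s)$.

If $\|Y(s)\|>t$, choose a unit vector $y$ with $|Yy|>t$. Then $|x|<2|Yy|$, so (3.1) shows that $\operatorname{Re}\Theta(s)$ has an eigenvalue above $1/4$. Thus $h(s)>1/4$.

By the Herglotz representation (Garnett, 2007, Chapter I), there are $c\ge0$ and a positive measure $\mathfrak m$ such that
$$h(\sigma-ik)=c\sigma+\frac1\pi\int_{\mathbb R}\frac{\sigma\,d\mathfrak m(\lambda)}{\sigma^2+(k-\lambda)^2}.$$
Letting $\sigma\to\infty$ gives $c=0$ and $\mathfrak m(\mathbb R)=\pi\lim\sigma h(\sigma)\le\pi\gamma N/t$. The Poisson integral is bounded by the Hardy–Littlewood maximal function of $\mathfrak m$. That function exceeds $1/4$ on a set of measure at most $12\,\mathfrak m(\mathbb R)$. ∎

## 4 The scattering problem at real frequencies

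We fix smooth cut-off functions with values in $[0,1]$: $\chi_0\in C_c^\infty(B_2)$ equals $1$ near $\overline{B_1}$, and $\chi\in C_c^\infty(B)$ equals $1$ on $B_2$.

### 4.1 Reduction to a matrix

Given $K,L\ge1$, let $\Pi$ be the spectral projection of $M_B$ for $0<|\lambda|\le LK$. Define
$$T=\Pi\chi:\mathcal H\to\operatorname{ran}\Pi,\qquad Y(s)=TR(s)T^*.$$
The operator $T$ does not depend on $s$, and $\|T\|\le1$. By Lemmas 2.1 and 2.2, $Y$ satisfies the assumptions of Lemma 3.1 with
$$\gamma=c_0^{-1},\qquad N\le C_W(LK)^n. \tag{4.1}$$

**Proposition 4.1** (Reduction to finite dimension). *There are $L$, $C_*$ and $K_*\ge k_0+1$, depending only on $n,c_0,k_0$, such that for $K\ge K_*$,*
$$\|R_B(s)\|\le C_*(1+\|Y(s)\|)\qquad\text{for }s=\sigma-ik,\quad 0<\sigma\le1,\quad K\le k\le2K.$$

*Proof.* Note that $K\le|s|\le3K$. Let $F\in\mathcal H_B$, $U=R(s)F$ and $W=\chi U$. The proof has three parts.

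(a) *(The field away from the scatterer).* By Lemma 2.1,
$$(s+M_0)\big((1-\chi_0)U\big)=(1-\chi_0)F-A(\nabla\chi_0)U.$$
Since $U=W$ on the support of $\chi_0$, the bound (2.6) gives
$$\|U\|_B\le C(\|W\|+\|F\|). \tag{4.2}$$

(b) *(The field near the scatterer).* We have
$$(Z(s)+M_B)W=\widetilde F:=\chi F+A(\nabla\chi)U,\qquad\|\widetilde F\|\le C(\|W\|+\|F\|), \tag{4.3}$$
where the bound follows from (4.2). Decompose $W=W_0+W_1+W_2$, with $W_0\in\ker M_B$, $W_1=\Pi W=TU$, and $W_2$ in the spectral subspace for $|\lambda|>LK$. By (2.2),
$$\|W_2\|\le\frac{\|M_BW\|}{LK}\le\frac{3c_0^{-1}K\|W\|+\|\widetilde F\|}{LK}.$$
The kernel of $M_B$ is infinite-dimensional and is treated by coercivity. Testing (4.3) with $W_0$ gives $s(W_0,Q(s)W)=(W_0,\widetilde F)$. By (2.2) again,
$$c_0\|W_0\|\le c_0^{-1}\|W_1+W_2\|+K^{-1}\|\widetilde F\|.$$
Together, these estimates yield
$$\|W\|\le C\big(\|TU\|+\|F\|+(L^{-1}+K^{-1})\|W\|\big),$$
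with $C$ independent of $L$ and $K$. For large $L$ and $K_*$ the last term is absorbed, and (4.2) gives
$$\|R(s)F\|_B\le C(\|TR(s)F\|+\|F\|)\qquad\text{for all }F\in\mathcal H_B. \tag{4.4}$$

(c) *(Duality).* Parts (a) and (b) apply equally to $R(s)^*=(Z(s)^*-M)^{-1}$, because (2.2) and (2.6) are invariant under taking adjoints. Since $T^*=\chi\Pi$ maps into $\mathcal H_B$, the adjoint version of (4.4) gives
$$\|TR(s)\mathbb 1_B\|=\|\mathbb 1_BR(s)^*T^*\|\le C(\|Y(s)\|+1).$$
Inserting this in (4.4) completes the proof. ∎

### 4.2 Passage to the imaginary axis

Unique continuation can fail for rough coefficients, so (1.2) and (1.3) need not be well posed at every $k$. The next lemma constructs the resolvent wherever $\rho$ is finite. It uses a resolvent identity of the type introduced by Vodev (2014).

**Lemma 4.2.** *If $k\ge K_*$ and $\rho(k)<\infty$, then $R_B(\sigma-ik)$ converges in operator norm as $\sigma\downarrow0$. The limit maps the data to the restriction of an outgoing solution.*

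*Proof.* Let $s=\sigma-ik$ and $s'=\sigma'-ik$ with $\sigma,\sigma'\in(0,1]$, and put $S=R_0(s')-R_0(s)$. For $F\in\mathcal H_B$ and $U=R(s)F$ we have
$$(1-\chi)U=R_0(s)F_1,\qquad F_1=(1-\chi)F-A(\nabla\chi)U. \tag{4.5}$$
Consider the field $U+(1-\chi_0)SF_1=\chi U+(1-\chi_0)R_0(s')F_1$. By Lemma 2.1, the operator $Z(s')+M$ maps it to $F+F_2$, where
$$F_2=(Z(s')-Z(s))\chi U-A(\nabla\chi_0)SF_1\in\mathcal H_B.$$
Hence $R(s')F-R(s)F=(1-\chi_0)SF_1-R(s')F_2$, and
$$\|R_B(s')-R_B(s)\|\le C(1+\rho(k))^2\big(\|Z(s')-Z(s)\|+\|\mathbb 1_BS\mathbb 1_B\|\big).$$
The right-hand side tends to zero with $\sigma,\sigma'$. As $M$ is closed, the equation and the boundary conditions for $\chi U$ persist in the limit. Formula (4.5) provides the outgoing extension. ∎

We define $\mathcal R(k)$ and $\mathcal R_{\rm Max}(k)$ by this limit. They are the usual outgoing resolvents whenever the classical limiting absorption principle applies. By (2.5) and the definition of $\rho$,
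$$k\|\mathcal R(k)\|\le\rho(k)\qquad\text{and}\qquad\|\mathcal R_{\rm Max}(k)\|\le\rho(k). \tag{4.6}$$

### 4.3 Bounds for most frequencies

**Theorem 4.3** (Weak-type resolvent bound). *Consider the acoustic or electromagnetic problem of Section 2, with a material law satisfying (2.1)–(2.2). For all $K\ge K_*$ and $t>0$,*
$$\big|\{k\in[K,2K]:\rho(k)>t\}\big|\le C\,\frac{K^n}{t}.$$
*In particular, the outgoing resolvent exists for almost every $k\ge K_*$. The constant depends only on $n,c_0,k_0,C_W$. For sound-soft obstacles it is independent of the compact set $O\subset B_1$.*

*Proof.* Let $t\ge2C_*$. If $\rho(k)>t$, then $\sup_\sigma\|Y(\sigma-ik)\|>t/(2C_*)$ by Proposition 4.1. The claim follows from Lemma 3.1 and (4.1). For $t<2C_*$, the measure is at most $K\le2C_*K^n/t$. ∎

**Corollary 4.4.** *Let $\delta>0$ and let the assumptions of Theorem 4.3 hold.*

*(a) Let $\omega:[1,\infty)\to(0,\infty)$ be nondecreasing, with*
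$$\int_1^\infty\frac{dk}{k\,\omega(k)}<\infty. \tag{4.7}$$
*Then there is a set $J$ with $|J|\le\delta$ such that $\rho(k)\le C_\omega\delta^{-1}k^n\omega(k)$ for $k\in[K_*,\infty)\setminus J$. For these $k$,*
$$\|\mathcal R(k)\|\le C_\omega\delta^{-1}k^{n-1}\omega(k),\qquad\text{respectively}\qquad\|\mathcal R_{\rm Max}(k)\|\le C_\omega\delta^{-1}k^3\omega(k).$$

*(b) For $K\ge K_*$, we have $\rho(k)\le C\delta^{-1}K^{n-1}$ on $[K,2K]$ outside a set of measure at most $\delta K$.*

*Proof.* For (a), apply Theorem 4.3 with $K=2^jK_*$ and $t=\lambda K^n\omega(K)$. The exceptional sets have total measure at most $C\lambda^{-1}\sum_{j\ge0}1/\omega(2^jK_*)$. The sum is finite by (4.7), and we take $\lambda=C_\omega/\delta$. For (b), take $t=CK^{n-1}/\delta$. ∎

In two dimensions, part (b) says that $\|\mathcal R(k)\|$ is bounded on all but an arbitrarily small fraction of each octave, whatever the obstacle.

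### 4.4 Black-box operators

Let $P$ be a self-adjoint black-box Hamiltonian that equals $-\Delta$ outside $B_1$, and let $P^\sharp$ be its reference operator on a torus containing $B$; see Sjöstrand & Zworski (1991) or Dyatlov & Zworski (2019, Chapter 4). Assume that $P^\sharp$ has $O(\Lambda^{n^\sharp})$ eigenvalues of modulus at most $\Lambda^2$, where $n^\sharp\ge n$. In this setting the exponent in (1.1) is $5n^\sharp/2+\epsilon$. The following bound, summed over octaves, lowers it to $n^\sharp-1+\epsilon$.

**Proposition 4.5** (Black-box bound). *For $K\ge1$ and $t>0$,*
$$\Big|\Big\{k\in[K,2K]:\sup_{0<\sigma\le1}\|\mathbb 1_B(P-k^2-i\sigma)^{-1}\mathbb 1_B\|>t\Big\}\Big|\le C\,\frac{K^{n^\sharp-1}}{t}.$$

*Proof.* Let $\Pi$ be the spectral projection of $P^\sharp$ for $|\lambda|\le(LK)^2$, and let $T=\Pi\chi$. Let $u=(P-k^2\mp i\sigma)^{-1}f$, with $f$ supported in $B$. Caccioppoli's inequality gives
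$$\|[\Delta,\chi_0]u\|\le C(K\|\chi u\|+K^{-1}\|f\|),\qquad\|[\Delta,\chi]u\|\le C(K\|u\|_B+K^{-1}\|f\|).$$
The first estimate and the bound on $G$ in Section 2.4 yield $\|u\|_B\le C(\|\chi u\|+K^{-1}\|f\|)$. The second yields
$$\|(1-\Pi)\chi u\|\le(LK)^{-2}\|P^\sharp\chi u\|\le CL^{-2}(\|u\|_B+K^{-1}\|f\|).$$
For large $L$ we obtain $\|u\|_B\le C(\|Tu\|+K^{-1}\|f\|)$. Using this with both signs, as in part (c) above, gives
$$\|\mathbb 1_B(P-k^2-i\sigma)^{-1}\mathbb 1_B\|\le C_1\big(K^{-1}+\|Y(\sigma-ik^2)\|\big),\qquad Y(s)=T(s+iP)^{-1}T^*.$$
Lemma 3.1 applies with $\gamma=1$ and $N\le CK^{n^\sharp}$. For $t\ge2C_1/K$, it bounds the measure of the exceptional values of $k^2$ by $CK^{n^\sharp}/t$. Passing from $k^2$ to $k$ gains a factor $1/(2K)$. For smaller $t$ the claim is trivial. ∎

## 5 Optimality of the bounds

A quasimode makes the resolvent large on a short interval around its frequency. To match Theorem 4.3, we need about $K^n$ quasimodes per octave whose intervals do not overlap. We obtain the separation by averaging over parameters of the scatterer, an idea used for flat tori by Sarnak (1997).

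In this section $K$ is a large power of $2$, and $c_*>0$ is a small constant depending only on $n$. We write $r(k)$ for $k\|\mathcal R(k)\|$ or $\|\mathcal R_{\rm Max}(k)\|$. By Theorem 4.3, it is defined for almost every large $k$.

### 5.1 Two families of scatterers

**An open cavity.** Let $a=(a_1,\dots,a_{n-1})\in[2,3]^{n-1}$. Write $x=(\varrho\cos\theta,\varrho\sin\theta,z_2,\dots,z_{n-1})$; for $n=2$ there are no $z$ variables. Put
$$D=\{0<\varrho<1,\ |\theta|<\pi/(2a_1),\ 0<z_i<\pi/a_i\},$$
and let $O$ be the closure of $\big((\tfrac1{20},2)\times(-2,2)^{n-1}\big)\setminus\overline D$. The medium is homogeneous.

The tip of the convex set $D$ protrudes from the box. Thus $O$ is a block containing a funnel-shaped cavity that is open at its narrow end, and the exterior is connected. The obstacle is Lipschitz: the faces meeting along the rim of the opening have linearly independent normals, and elsewhere $\partial O$ is locally the boundary of a convex set. A dilation by a power of $2$ places $O$ in $B_1$. This changes only the constants below, so we keep the present units.

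Let $I_K$ be the set of integer tuples $\iota=(m,l,p_2,\dots,p_{n-1})$ with
$$0.55K\le m\le0.56K,\qquad1\le l\le c_*K,\qquad c_*K\le p_i\le2c_*K.$$
Let $\nu=a_1m$, let $j=j_{\nu,l}$ be the $l$-th positive zero of the Bessel function $J_\nu$, and define $\kappa_\iota>0$ by
$$\kappa_\iota^2=j^2+\sum_{i=2}^{n-1}a_i^2p_i^2. \tag{5.1}$$
The number $j^2$ is the $l$-th Dirichlet eigenvalue of $-\partial_\varrho^2+(\nu^2-\frac14)\varrho^{-2}$ on $(0,1)$. Trial functions supported in $(0.95,1)$ give $j^2\le(\nu/0.95)^2+(20\pi l)^2$. Together with the classical inequality $j>\nu$, this shows for small $c_*$ that
$$1.1K\le\nu<j\le1.1\nu,\qquad j\le\kappa_\iota\le1.9K. \tag{5.2}$$

**A smooth medium.** Let $O=\emptyset$, $a\in[2,3]^{n-1}$ and $b\in[1,\frac32]$. The torus $(\mathbb R/2\pi\mathbb Z)^{n-1}$ embeds as a hypersurface in $B_1$. Use coordinates $(\theta,y)$, $|y|<1$, on a tubular neighbourhood of it. Choose smooth positive definite coefficients $\alpha(x),\beta(x)$, equal to the identity outside $B_1$, such that for $|y|<\frac12$,
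$$\alpha^{-1}\nabla u\cdot\nabla\bar u\,dx=\Big(\sum_ia_i^2|\partial_{\theta_i}u|^2+|\partial_yu|^2\Big)d\theta\,dy,\qquad\beta\,dx=(1-b^2y^2)\,d\theta\,dy.$$
Here $I_K$ consists of all $\iota=(m,l)\in\mathbb Z^{n-1}\times\mathbb Z$ with $0.55K\le|m|\le0.56K$, $m_i\ge c_*K$ and $0\le l\le c_*K$. We define $\kappa_\iota>0$ by
$$\kappa_\iota^2=\sum_ia_i^2m_i^2+(2l+1)\,b\,\kappa_\iota. \tag{5.3}$$

In both families, $\kappa_\iota\in[1.1K,1.9K]$. The set $I_K$ does not depend on the parameters and has at least $cK^n$ elements.

### 5.2 Quasimodes

**Lemma 5.1.** *Consider the sound-soft cavity, the perfectly conducting cavity with $n=3$, or the smooth medium. There is $c\in(0,1)$ such that for large $K$, all $\iota\in I_K$ and almost all $k\in[K,2K]$,*
$$r(k)\ge\frac{c}{|k-\kappa_\iota|+e^{-cK}}.$$

*Proof.* A field with support in $B$ that satisfies the boundary conditions is recovered by applying the resolvent to its residual. This is clear for $\operatorname{Re}s>0$ and persists in the limit by Lemma 4.2. It therefore suffices to construct such a field with relative residual $O(e^{-cK})$ at $\kappa=\kappa_\iota$.

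(a) *(Sound-soft cavity).* A Dirichlet eigenfunction of $D$ with eigenvalue $\kappa^2$ is
$$u=\psi\prod_i\sin(a_ip_iz_i),\qquad\psi=J_\nu(j\varrho)\sin\big(\nu\theta+\tfrac{m\pi}2\big).$$
By (5.2), the function $w=\sqrt\varrho\,J_\nu(j\varrho)$ is positive on $(0,\frac12]$ and satisfies there
$$w''=\big((\nu^2-\tfrac14)\varrho^{-2}-j^2\big)w\ge\nu^2w.$$
Thus $e^{\nu\varrho}(w'-\nu w)$ is nondecreasing. It is positive near $0$, so $w'\ge\nu w$, and $w(\varrho)\le e^{-\nu/4}w(\varrho+\frac14)$ for $\varrho\le\frac14$. With Caccioppoli's inequality this gives
$$K\|\psi\|_{\{\varrho<1/5\}}+\|\nabla\psi\|_{\{\varrho<1/5\}}\le CKe^{-K/4}\|\psi\|, \tag{5.4}$$
where the norms are taken in the planar sector.

Let $\zeta(\varrho)$ be smooth, zero for $\varrho\le\frac1{10}$ and one for $\varrho\ge\frac15$. On the support of $\zeta u$ we have $x_1\ge1/(10\sqrt2)>1/20$, so $\zeta u$ vanishes near the opening. Its extension by zero lies in $H_0^1(\Omega)$. Its residual in $\Omega$ is $2\nabla\zeta\cdot\nabla u+u\Delta\zeta$, which is exponentially small by (5.4).

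(b) *(Perfectly conducting cavity).* With $z=z_2$ and $q=a_2p_2$, put
$$E=\big(-q\,\partial_1\psi\sin qz,\ -q\,\partial_2\psi\sin qz,\ j^2\psi\cos qz\big),\qquad H=-i\kappa\,(\partial_2\psi,\ -\partial_1\psi,\ 0)\cos qz.$$
Direct calculation shows that $U=(E,H)$ satisfies $M_0U=i\kappa U$ in $D$, and that the tangential part of $E$ vanishes on $\partial D$. Hence $\zeta U\in D(M)$ and $(M-i\kappa)(\zeta U)=A(\nabla\zeta)U$. This residual is exponentially small relative to $\|\zeta U\|\ge cK^2\|\psi\|$, by (5.4).

(c) *(Smooth medium).* Let $w(y)=h_l(\sqrt{b\kappa}\,y)$, where $h_l$ is the $l$-th Hermite function. Then
$$w''=b\kappa\,(b\kappa y^2-2l-1)\,w,$$
and by (5.3), $u=e^{im\cdot\theta}w(y)$ solves the homogeneous equation (1.2) for $|y|<\frac12$.

For $|y|\ge\frac18$ and small $c_*$, the coefficient of $w$ is at least $K^2/100$. Since $w$ decays at infinity, comparison with exponentials gives $\|w\|_{\{|y|>1/4\}}\le e^{-K/80}\|w\|$. Multiply $u$ by a cut-off function that is supported in $|y|<\frac12$ and equals one for $|y|\le\frac13$. By Caccioppoli's inequality, the residual is again exponentially small. ∎

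### 5.3 Separation of the frequencies

**Lemma 5.2.** *Let $\delta_K=K^{1-n}(\log K)^{-3}$. In both families, for almost every choice of the parameters, the following holds for all sufficiently large powers $K$ of $2$: at least half of the indices $\iota\in I_K$ satisfy*
$$|\kappa_\iota-\kappa_{\iota'}|>\delta_K\qquad\text{for all }\iota'\in I_K\setminus\{\iota\}.$$

*Proof.* Let $P(\iota,\iota')$ be the measure of the set of parameters for which $|\kappa_\iota-\kappa_{\iota'}|\le\delta_K$. We show that, for each $\iota$,
$$\sum_{\iota'\ne\iota}P(\iota,\iota')\le C\delta_KK^{n-1}\log K=C(\log K)^{-2}. \tag{5.5}$$
By Markov's inequality, the assertion then fails at a given $K$ on a parameter set of measure at most $2C(\log K)^{-2}$. This is summable over powers of $2$, and the Borel–Cantelli lemma finishes the proof.

(a) *(Cavity, $p\ne p'$).* Here $n\ge3$. On the set in question, $|\kappa_\iota^2-\kappa_{\iota'}^2|\le4K\delta_K$. Choose $i$ with $|p_i-p_i'|=|p-p'|_\infty$. By (5.1), $\kappa_\iota^2-\kappa_{\iota'}^2$ is monotone in $a_i$, with derivative of modulus at least $cK|p-p'|_\infty$. Hence $P\le C\delta_K/|p-p'|_\infty$. There are $O(K^2)$ choices of $(m',l')$, and $\sum_{p'\ne p}|p-p'|_\infty^{-1}\le CK^{n-3}\log K$. This contribution obeys (5.5).

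(b) *(Cavity, $p=p'$).* Now $|j-j'|\le2\delta_K$ on the set in question. If $m=m'$, the set is empty, because the zeros of $J_\nu$ are more than $\pi$ apart for $\nu>\frac12$. Let therefore $m>m'$; the case $m<m'$ is symmetric.

We use the formula of Watson (1944, §15.6),
$$\frac{dj_{\nu,l}}{d\nu}=2j_{\nu,l}\int_0^\infty\mathsf K_0(2j_{\nu,l}\sinh t)\,e^{-2\nu t}\,dt,$$
where $\mathsf K_0$ and $\mathsf K_1=-\mathsf K_0'$ are the modified Bessel functions. It can be written as $\nu\,dj/d\nu=\Psi(\nu,j)$, with
$$\Psi(\nu,j)=2j\int_0^\infty\mathsf K_0(\xi)\,e^{-2\tau}\,d\tau,\qquad\xi=2j\sinh(\tau/\nu).$$
The function $\Psi$ does not depend on $l$. For $\nu,j\in[K,2K]$ we have $\xi\ge\tau$, and $\xi\le5$ when $\tau\le1$. Since $\mathsf K_0$ and $\mathsf K_1$ are positive and decreasing, and $\xi\mathsf K_1(\xi)\le1$, it follows that
$$\partial_\nu\Psi=\frac{4j^2}{\nu^2}\int_0^\infty\mathsf K_1(\xi)\,\tau\cosh(\tau/\nu)\,e^{-2\tau}d\tau\ \ge\ \mathsf K_1(5)\int_0^1\tau e^{-2\tau}d\tau=:c_1,$$
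$$|\partial_j\Psi|=2\Big|\int_0^\infty\big(\mathsf K_0(\xi)-\xi\mathsf K_1(\xi)\big)e^{-2\tau}d\tau\Big|\le2\int_0^\infty(\mathsf K_0(\tau)+1)\,e^{-2\tau}d\tau=:C_2.$$
The difference $d(a_1)=j_{a_1m,l}-j_{a_1m',l'}$ therefore satisfies
$$a_1d'(a_1)=\Psi(\nu,j)-\Psi(\nu',j')\ge2c_1(m-m')-C_2|d(a_1)|.$$
For large $K$, we obtain $d'\ge c_1(m-m')/3$ wherever $|d|\le2\delta_K$. So $d$ crosses $[-2\delta_K,2\delta_K]$ at most once, and $P\le C\delta_K/|m-m'|$. Summation over $m'$ and $l'$ gives $C\delta_KK\log K$, which obeys (5.5).

(c) *(Smooth medium).* Subtracting the two equations (5.3) shows that, on the set in question,
$$\Big|\sum_ia_i^2(m_i^2-m_i'^2)+2(l-l')\,b\kappa_\iota\Big|\le CK\delta_K.$$
Since $\kappa_\iota$ increases with $b$, we have $\partial_b(b\kappa_\iota)\ge K$. For $l\ne l'$, varying $b$ thus gives $P\le C\delta_K/|l-l'|$. For $l=l'$, varying a suitable $a_i$ gives $P\le C\delta_K/|m-m'|_\infty$. Summation over $\iota'$ yields (5.5). ∎

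### 5.4 The lower bound

**Theorem 5.3** (Optimality). *For almost every choice of the parameters, each of the three scattering problems of Lemma 5.1 has the following property. There is $c>0$ such that, for all sufficiently large powers $K$ of $2$,*
$$\big|\{k\in[K,2K]:r(k)>t\}\big|\ge c\,\frac{K^n}{t}\qquad\text{whenever}\quad K^{n-1}(\log K)^3\le t\le e^{cK}.$$

*Proof.* Let $c'$ be the constant of Lemma 5.1, and let $\delta_K^{-1}\le t\le e^{c'K/2}$. For large $K$, we have $r(k)>t$ almost everywhere on each interval $|k-\kappa_\iota|<c'/(2t)$, and these intervals lie in $[K,2K]$. By Lemma 5.2, at least half of them are pairwise disjoint. Each has length $c'/t$, and $I_K$ has at least $cK^n$ elements. ∎

**Corollary 5.4** (Admissible growth rates). *For a nondecreasing function $\omega:[1,\infty)\to(0,\infty)$, the following statements are equivalent.*

*(i) The integral condition (4.7) holds.*

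*(ii) For every sound-soft Lipschitz obstacle in $\mathbb R^n$ with connected exterior, $\|\mathcal R(k)\|=O(k^{n-1}\omega(k))$ outside a set of finite measure.*

*(iii) The same bound holds for every smooth, nondispersive, positive definite medium in (1.2), without obstacle.*

*(iv) For every perfectly conducting Lipschitz obstacle in $\mathbb R^3$ with connected exterior, $\|\mathcal R_{\rm Max}(k)\|=O(k^3\omega(k))$ outside a set of finite measure.*

*Proof.* By Corollary 4.4, (i) implies the other statements.

If (i) fails, then $\sum_K1/\omega(2K)=\infty$, where $K$ runs over the powers of $2$. Take a scatterer from Theorem 5.3 and any $\lambda>0$, and put $t_K=\lambda(2K)^n\omega(2K)$. For large $K$ we have $t_K\ge K^{n-1}(\log K)^3$. The terms with $t_K>e^{cK}$ contribute only a finite amount to the divergent sum. For each remaining large $K$, Theorem 5.3 gives $r(k)>\lambda k^n\omega(k)$ on a subset of $[K,2K]$ of measure at least $c/(2^n\lambda\,\omega(2K))$. These subsets have infinite total measure, for every $\lambda$. Hence (ii), (iii) and (iv) fail. ∎

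In particular, the bound $k^{n-1}(\log k)^{1+\epsilon}$ is valid for every $\epsilon>0$ and false for $\epsilon=0$.

## 6 Boundary integral operators and Galerkin discretizations

Without a resolution condition, Galerkin matrices for scattering problems can be singular; see Chaumont-Frelet & Sauter (2026). Theorem 4.3 is uniform in the space $V$, and so it limits how often they can be nearly singular.

We use the norm $\|q\|_k^2=k^2\|q\|^2+\|\nabla q\|^2$ and consider two settings.

(a) *Boundary elements.* Let $\Gamma\subset B_1$ be the boundary of a Lipschitz domain, and let $S_k$ be the Helmholtz single layer operator on $\Gamma$. Equip $H^{-1/2}(\Gamma)$ with the norm $\|\varphi\|_{k,*}=\sup_{q\in H^1(\mathbb R^n)}|\langle\varphi,q\rangle_\Gamma|/\|q\|_k$. For a closed subspace $X$, let $\gamma(k)$ be the inf-sup constant of $\langle\psi,S_k\varphi\rangle_\Gamma$ on $X\times X$ in this norm.

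(b) *Finite elements.* Let $D\Subset B_1$ be a Lipschitz domain with connected exterior that contains the obstacle and the inhomogeneity. Let $V_h$ be a finite-dimensional space of restrictions to $D\setminus O$ of functions in $H_0^1(\Omega)$. Let $\gamma(k)$ be the inf-sup constant on $V_h\times V_h$, in the norm $\|\cdot\|_k$, of the weak form of (1.2) with the exact Dirichlet-to-Neumann operator on $\partial D$.

**Theorem 6.1** (Stability on arbitrary meshes). *In both settings, for $K\ge K_*$ and $\eta>0$,*
$$\big|\{k\in[K,2K]:\gamma(k)<\eta\}\big|\le CK^{n+1}\eta.$$
*The constant depends only on $n,c_0,k_0$. It is independent of the geometry and of the spaces $X$ and $V_h$.*

*Proof.* For a suitable space $V$ in Section 2.2, we show that
$$\gamma(k)^{-1}\le C(1+k\rho(k)). \tag{6.1}$$
For $\eta$ below a fixed constant, the claim then follows from Theorem 4.3 with $t=c/(K\eta)$. For larger $\eta$ it is trivial. Let $s=\sigma-ik$ with $0<\sigma\le1$.

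(a) Take $O=\emptyset$, $Q=I$ and $V=\{q\in H^1(\mathbb R^n):\langle\psi,q\rangle_\Gamma=0\ \forall\psi\in X\}$. For $\varphi\in X$, let $u=G(s)(\varphi\,\delta_\Gamma)$ be the single layer potential. Then $\mathsf a_s(q,u)=0$ for all $q\in V$. Let $w$ be the $\|\cdot\|_k$-orthogonal projection of $u$ onto $V^\perp$, so that
$$\|w\|_k=\sup_{\psi\in X}|\langle\psi,u\rangle_\Gamma|/\|\psi\|_{k,*}.$$
The function $p=u-\chi w\in V$ satisfies (2.3) with $f=-s^2\chi w$ and $g=-\nabla(\chi w)$. By (2.4),
$$k\|u\|_B+\|\nabla u\|_B\le C(1+k\rho(k))\|w\|_k.$$
Since $|\langle\varphi,q\rangle_\Gamma|=|\mathsf a_s(\chi q,u)|$ for all $q\in H^1(\mathbb R^n)$, the left-hand side is at least $c\|\varphi\|_{k,*}$. The single layer operator is continuous in $s$, and $\sigma\downarrow0$ gives (6.1).

(b) Take $V=\{q\in H_0^1(\Omega):q|_{D\setminus O}\in V_h\}$. Extend $u_h\in V_h$ to $p\in V$ by solving $\Delta p=s^2p$ outside $D$. Then $\mathsf a_s(q,p)$ depends only on $q|_{D\setminus O}$, and it is the Galerkin form with the Dirichlet-to-Neumann operator at $s$. Let $w\in V_h$ be its Riesz representative, so that
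$$\mathsf a_s(q,p)=k^2(q,w)_D+(\nabla q,\nabla w)_D\qquad\forall q\in V.$$
By (2.4), $\|u_h\|_k\le C(1+k\rho(k))\|w\|_k$. The exterior Dirichlet-to-Neumann operator is continuous up to $s=-ik$ by the classical limiting absorption principle. Letting $\sigma\downarrow0$ gives (6.1). ∎

Summing over octaves as in Corollary 4.4, we find $\gamma(k)^{-1}\le C_\omega\delta^{-1}k^{n+1}\omega(k)$ for $k\ge K_*$ outside a set of measure $\delta$. This set depends on the chosen space. For $X=H^{-1/2}(\Gamma)$, the operator $S_k$ is Fredholm of index zero, so the same bound holds for $\|S_k^{-1}\|$ in the weighted norms, on every Lipschitz boundary.

## References

Agmon, S. (1975) Spectral properties of Schrödinger operators and scattering theory. *Ann. Scuola Norm. Sup. Pisa (4)*, 2, 151–218.

Aizenman, M., Elgart, A., Naboko, S., Schenker, J. H. & Stolz, G. (2006) Moment analysis for localization in random Schrödinger operators. *Invent. Math.*, 163, 343–413.

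Betcke, T., Chandler-Wilde, S. N., Graham, I. G., Langdon, S. & Lindner, M. (2011) Condition number estimates for combined potential integral operators in acoustics and their boundary element discretisation. *Numer. Methods Partial Differential Equations*, 27, 31–69.

Birman, M. Sh. & Solomyak, M. Z. (1987) Weyl asymptotics of the spectrum of the Maxwell operator for domains with a Lipschitz boundary. *Vestnik Leningrad Univ. Math.*, 20(3), 15–21.

Burq, N. (1998) Décroissance de l'énergie locale de l'équation des ondes pour le problème extérieur et absence de résonance au voisinage du réel. *Acta Math.*, 180, 1–29.

Capdeboscq, Y. (2012) On the scattered field generated by a ball inhomogeneity of constant index. *Asymptot. Anal.*, 77, 197–246.

Chandler-Wilde, S. N. & Sadeghi, S. (2026) Integral equation methods for scattering by general compact obstacles: wavenumber-explicit estimates. arXiv:2601.19456.

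Chaumont-Frelet, T., Moiola, A. & Spence, E. A. (2023) Explicit bounds for the high-frequency time-harmonic Maxwell equations in heterogeneous media. *J. Math. Pures Appl.*, 179, 183–218.

Chaumont-Frelet, T. & Sauter, S. (2026) On singular Galerkin discretizations for three models in high-frequency scattering. arXiv:2602.03428.

Dyatlov, S. & Zworski, M. (2019) *Mathematical Theory of Scattering Resonances*. American Mathematical Society.

Galkowski, J., Rachh, M. & Spence, E. A. (2025) Helmholtz boundary integral methods and the pollution effect. arXiv:2507.22797.

Garnett, J. B. (2007) *Bounded Analytic Functions*, revised 1st edn. Springer.

Lafontaine, D., Spence, E. A. & Wunsch, J. (2021) For most frequencies, strong trapping has a weak effect in frequency-domain scattering. *Comm. Pure Appl. Math.*, 74, 2025–2063.

Loomis, L. H. (1946) A note on the Hilbert transform. *Bull. Amer. Math. Soc.*, 52, 1082–1086.

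*Maxwell's equations in exterior domains: nontrapping resolvent estimates and analysis of PML truncation* (2026). arXiv:2612.07811.

Naboko, S. N. (1990) Nontangential boundary values of operator-valued R-functions in a half-plane. *Leningrad Math. J.*, 1, 1255–1278.

Nick, J., Burkhard, S. & Lubich, C. (2023) Time-dependent electromagnetic scattering from dispersive materials. arXiv:2310.17599.

Sarnak, P. (1997) Values at integers of binary quadratic forms. *CMS Conf. Proc.*, 21, 181–203.

Sjöstrand, J. & Zworski, M. (1991) Complex scaling and the distribution of scattering poles. *J. Amer. Math. Soc.*, 4, 729–769.

Vodev, G. (2014) Semi-classical resolvent estimates and regions free of resonances. *Math. Nachr.*, 287, 825–835.

Watson, G. N. (1944) *A Treatise on the Theory of Bessel Functions*, 2nd edn. Cambridge University Press.
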